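\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theoremA}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\WA}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ST}{\mathsf{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ear}{\mathrm{e}}

\begin{document}

\title[Bounded solutions of NLS on the line]
{Non-uniqueness of bounded solutions of nonlinear Schr\"odinger equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that bounded solutions of $iu_t+\frac12u_{xx}=\pm|u|^{p-1}u$ on the real line are not determined by their initial data when $p\ge 9$ is an odd integer. For a set of smooth data which is dense in $C_0(\rr)$, we construct two different continuous solutions that vanish at spatial infinity. Hence the uniqueness theorem of Chapouto, Killip and Vi\c{s}an for bounded solutions of KdV has no analogue for these equations. We also prove, for every locally Lipschitz nonlinearity, that any positive Sobolev regularity on a single interval restores uniqueness.
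\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the uniqueness of bounded solutions of the nonlinear Schr\"odinger equation on the line, when nothing is assumed about their mass or their derivatives.\smallskip

The equation is
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\partial_x^2u=\mu|u|^{2k}u,\qquad x\in\rr,
\end{equation}
where $k$ is a positive integer and $\mu=\pm1$. As in \cite{CKV}, a {\it bounded solution} on $[0,T]$ is a distributional solution $u\in L^\infty((0,T)\times\rr)$ such that $t\mapsto u(t)\in L^\infty(\rr)$ is weak-$*$ continuous on $[0,T]$.

Two bounded solutions with the same datum coincide if their difference lies in $L^\infty_tL^2_x$, by Gronwall's lemma. Without this assumption the argument breaks down: waves of high frequency travel arbitrarily fast, and could enter from infinity. For the Korteweg--de Vries equation, A. Chapouto, R. Killip and M. Vi\c{s}an \cite{CKV} used complete integrability to prove that bounded solutions are nevertheless unique.

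For \eqref{nls}, unconditional uniqueness in Sobolev spaces has been studied since the work of T. Kato \cite{Ka}, and bounded data are considered, among other places, in \cite{DSS,KWXZ}. The uniqueness results known to us for such data require some regularity uniformly in $x$. For instance, \cite[Lemma 38]{KWXZ} treats classical solutions of the cubic equation with $u$ and $\partial_xu$ bounded. In the opposite direction, the examples of non-uniqueness in \cite{Ch,Pe} are periodic distributions, so rough that the nonlinear term needs a special definition. Whether boundedness alone suffices has, to our knowledge, remained open. We give a negative answer for all odd powers from nine on.\smallskip

Let $C_0(\rr)$ be the space of continuous functions vanishing at infinity, and let $\WA\subset C_0(\rr)$ be the Wiener algebra of functions with integrable Fourier transform. It contains $H^1(\rr)$, and \eqref{nls} is locally well posed in it.

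\begin{theoremA}\label{th-main1}
Let $k\ge4$, $\mu=\pm1$, and let $v\in C([0,T];\WA)$ be a nonzero solution of \eqref{nls}. For every $\e>0$ there are two solutions
\[
u^0,\,u^1\in C([0,T];C_0(\rr))
\]
of \eqref{nls} such that $u^0(0)=u^1(0)$, but $u^0\not\equiv u^1$ on $[0,t]\times\rr$ for every $t>0$. Moreover, $\|u^\nu-v\|_{L^\infty}<\e$ for $\nu=0,1$, and $u^\nu(0)-v(0)$ is smooth and vanishes on $(-\infty,1/\e]$.
\end{theoremA}

Taking $v(0)\in C_c^\infty(\rr)$, we see that the smooth data with two different local solutions are dense in $C_0(\rr)$. Uniqueness fails even among arbitrarily small solutions of the defocusing equation.\smallskip

The initial datum is a sum of infinitely many wave trains, which we call {\it layers}. Each layer is much farther away, and much faster, than the preceding one. The proof has two ingredients:
\begin{itemize}
\item[a)] An averaging lemma. A fast layer acts on the slower ones only through the waves that it sends across the origin, and it does so by changing the lower order coefficients of the nonlinearity. We prove this by weakly nonlinear geometric optics in the Wiener algebra, in the manner of \cite{JMR,CDS}. The effect of high frequencies on low ones is also behind the instability results of \cite{CCT,CDS}.
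\item[b)] An amplifier. This is a layer which never reaches the origin under the pure power nonlinearity, but sends a short burst through it when the coefficients are slightly changed.
\end{itemize}
In the solution $u^0$ no layer is triggered. In $u^1$ every layer is triggered by faster ones. An infinite chain of actions of high frequencies on lower ones, with two possible outcomes, was used for the Navier--Stokes equations in \cite{CP}, with a different mechanism.

The main difficulty lies in b). A change of size $\rho$ in the coefficients produces waves of size $\rho$, and these change the coefficients only by $\rho^2$. So more than $1/\rho$ layers must cooperate, and yet the sum of their waves must be small in $L^\infty$. To achieve this we make the emitted waves converge at the origin, while the waves that produce them diverge. This uses a resonance of ten frequencies, which is the reason for the restriction $k\ge4$.\smallskip

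Our second result shows that the regularity in Theorem \ref{th-main1} cannot be raised in the Sobolev or H\"older scale, even locally.

\begin{theoremA}\label{th-main2}
Let $f:\cc\to\cc$ be locally Lipschitz, and let $u^0,u^1$ be bounded solutions of $i\partial_tu+\frac12\partial_x^2u=f(u)$ on $[0,T]$ with $u^0(0)=u^1(0)$. Assume that
\[
u^1-u^0\in L^2(0,T;H^s(I))
\]
for some $s>0$ and some nonempty open interval $I$. Then $u^0=u^1$.
\end{theoremA}

In particular, bounded solutions of class $C^1([0,T]\times\rr)$ are unique, with no condition on the growth of their derivatives. For $k=1,2,3$ our results do not decide whether merely bounded solutions are unique.\medskip

Here is the plan of the paper.\smallskip

\noindent - Section \ref{sec-res} introduces the resonant transport system that governs a single layer, and contains the averaging lemma.\smallskip

\noindent - In Section \ref{sec-amp} we construct the amplifier.\smallskip

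\noindent - In Section \ref{sec-chain} we connect infinitely many amplifiers and obtain Theorem \ref{th-main1}.\smallskip

\noindent - Section \ref{sec-uniq}, which is independent of the others, contains the proof of Theorem \ref{th-main2}.

\section{The resonant system}\label{sec-res}

In Sections \ref{sec-res}--\ref{sec-chain} we fix $k\ge4$ and $\mu$. The letters $c,C$ denote positive constants that depend only on $k$ and may change from line to line.

\subsection{Basic facts}
A {\it coefficient vector} is a tuple $g=(g_0,\dots,g_k)$ of real functions in $L^\infty(0,1)$ with $g_k=1$. We consider
\begin{equation}\label{nlsg}
i\partial_tu+\tfrac12\partial_x^2u=\mu\sum_{l=0}^kg_l(t)|u|^{2l}u ,
\end{equation}
which is \eqref{nls} when $g=\mathbf g:=(0,\dots,0,1)$. The norm of $\WA$ is invariant under translations, dilations, modulations and the group $S(t)=e^{it\partial_x^2/2}$.

For a summable family $\mathsf c=(\mathsf c_\zeta)_{\zeta\in\rr}\in\ell^1(\rr)$, put
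\[
\CR_l(\mathsf c)_\zeta=\sum \mathsf c_{\eta_1}\overline{\mathsf c_{\eta_2}}\,\mathsf c_{\eta_3}\cdots \mathsf c_{\eta_{2l+1}},
\]
where the sum runs over the {\it resonant} tuples, namely those with
\[
\eta_1-\eta_2+\dots+\eta_{2l+1}=\zeta,\qquad \eta_1^2-\eta_2^2+\dots+\eta_{2l+1}^2=\zeta^2 .
\]
The {\it resonant system} for $a=(a_\zeta(t,y))_{\zeta\in\rr}$ is
\begin{equation}\label{rs}
i(\partial_t+\zeta\partial_y)a_\zeta=\mu\sum_{l=0}^kg_l(t)\,\CR_l(a)_\zeta .
\end{equation}
We solve it in $\CX=\ell^1(\rr;C_0(\rr))$, with norm $\|a\|_\CX=\sum_\zeta\sup_y|a_\zeta|$.

Both \eqref{nlsg} and \eqref{rs} are understood in Duhamel form. Their nonlinearities are sums of bounded multilinear maps, so they are locally well posed in $\WA$ and $\CX$ respectively, in both time directions. Gronwall's lemma gives the usual {\it stability principle}: if a bounded family of functions satisfies Duhamel's formula on $[0,1]$, with bounded coefficients, up to an error $o(1)$, then the exact solutions with the same data eventually exist on $[0,1]$ and differ from them by $o(1)$.

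Our data for \eqref{rs} will have finitely many nonzero components, all in $C_c^\infty(\rr)$. Since $\|\CR_l(a)\|_{\ell^1(H^1)}\le C\|a\|_\CX^{2l}\|a\|_{\ell^1(H^1)}$, such solutions are continuous with values in $\ell^1(H^1)\subset\ell^1(\WA)$ as long as they exist in $\CX$.\smallskip

Averages are conveniently written as expectations. Let $\mathsf e$ be a Haar distributed character of the group $\rr^3$ with the discrete topology. Thus $\EE\,\mathsf e(p)=0$ for $p\ne0$. For $\mathsf c\in\ell^1(\rr)$ put
\[
Z[\mathsf c]=\sum_\zeta \mathsf c_\zeta\,\mathsf e(1,\zeta,\zeta^2),\qquad
\|\mathsf c\|_*=\sup_{\theta,\theta'\in\rr}\Big|\sum_\zeta \mathsf c_\zeta e^{i(\theta\zeta+\theta'\zeta^2)}\Big| .
\]
The law of $Z[\mathsf c]$ is rotation invariant, and
\begin{equation}\label{Zc}
\EE|Z[\mathsf c]|^2=\|\mathsf c\|_{\ell^2}^2,\qquad |Z[\mathsf c]|\le\|\mathsf c\|_*\le\|\mathsf c\|_{\ell^1},
\end{equation}
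because continuous characters are dense, by Kronecker's theorem. Every bounded rotation invariant random variable $Z$ satisfies
\begin{equation}\label{moments}
\EE\big[|z+Z|^{2l}(z+Z)\big]=\sum_{j=0}^l\binom{l+1}{j}\binom lj\,\EE|Z|^{2j}\,|z|^{2(l-j)}z .
\end{equation}
Hence, given $\mathsf c\in C([0,1];\ell^1(\rr))$, we can define a coefficient vector $g*\mathsf c$ by
\[
\sum_l(g*\mathsf c)_l(t)|z|^{2l}z=\sum_lg_l(t)\,\EE\big[|z+Z[\mathsf c(t)]|^{2l}(z+Z[\mathsf c(t)])\big].
\]

\subsection{Adding a fast layer}
Given a solution $a$ of \eqref{rs} and $N\geq1$, put $\zeta_N=N^2\zeta+N$ and
\begin{equation}\label{wN}
w_N(t,x)=\sum_\zeta a_\zeta\Big(t,\frac{x-Nt}{N^2}\Big)e^{i(\zeta_Nx-\zeta_N^2t/2)} .
\end{equation}
Then $w_N\to0$ in the sense of distributions as $N\to\infty$, and
\begin{equation}\label{wN-bound}
|w_N(t,x)|\le\big\|a\big(t,N^{-2}(x-Nt)\big)\big\|_* .
\end{equation}

\begin{lemma}\label{lem-avg}
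Let $a\in C([0,1];\ell^1(\WA))$ solve \eqref{rs} with coefficients $g$, and let $v\in C([0,1];\WA)$ solve \eqref{nlsg} with coefficients $g*a(\cdot,0)$. For large $N$, the solution $u_N$ of \eqref{nlsg} with coefficients $g$ and datum $v(0)+w_N(0)$ exists on $[0,1]$, and
\[
u_N-v-w_N\to0\quad\text{in } C([0,1];\WA).
\]
\end{lemma}

\begin{proof}
The family $v+w_N$ is bounded in $C([0,1];\WA)$. By stability, it suffices to show that it satisfies Duhamel's formula up to $o(1)$. Expand the nonlinearity of $v+w_N$ into monomials. The series converges absolutely in $L^1(0,1;\WA)$, uniformly in $N$, so we may treat them one at a time. Each has the form
\[
\mu g_l(s)\,f(s,x)\,b\Big(s,\frac{x-Ns}{N^2}\Big)e^{i(px-rs/2)} .
\]
Here $f$ is a product of factors $v,\bar v$, and $b$ is a product of factors $a_\zeta,\overline{a_\zeta}$. If $S_j$ is the signed sum of $\zeta^j$ over the factors of $b$, then
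\[
p=N^2S_1+NS_0,\qquad r=N^4S_2+2N^3S_1+N^2S_0 .
\]

\noindent{\it Case 1:} There is no factor $v$ or $\bar v$. Then $S_0=1$ and $p^2-r=N^4(S_1^2-S_2)$. We use the identity
\begin{equation}\label{galileo}
S(t)\big[e^{ipx}\phi(x/N^2)\big]=e^{i(px-p^2t/2)}\big(S(t/N^4)\phi\big)\Big(\frac{x-pt}{N^2}\Big)
\end{equation}
and the strong continuity of $S$ on $\WA$. With $y=(x-Nt)/N^2$, the Duhamel integral of the monomial equals
\[
\mu e^{i(px-p^2t/2)}\int_0^tg_l(s)\,e^{i(p^2-r)s/2}\,b\big(s,y-S_1(t-s)\big)\,ds+o(1).
\]
If $S_1^2\ne S_2$, this tends to $0$ in $\WA$, uniformly in $t$, by the Riemann--Lebesgue lemma. By \eqref{rs} and \eqref{galileo}, the contributions of the resonant monomials and of $S(t)w_N(0)$ add up to $w_N+o(1)$.\smallskip

\noindent{\it Case 2:} There is a factor $v$ or $\bar v$, so that $f(s)\in\WA$. Modulations act continuously on $\WA$. Writing $b(s)$ as a Fourier integral, unless $b\equiv1$, we see that $b(s,(x-Ns)/N^2)$ may be replaced by $b(s,0)$ at a cost $o(1)$. The $\WA$-norm of the Duhamel integral is then bounded by
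\[
\int_\rr\sup_{t\le1}\Big|\int_0^tg_l(s)\,b(s,0)\,\hat f(s,\eta)\,e^{is((p+\eta)^2-r)/2}\,ds\Big|\,d\eta .
\]
If $(S_0,S_1,S_2)\ne0$, then $(p+\eta)^2-r$ is a nonconstant polynomial in $N$ for all $\eta$ with at most one exception. So the integral tends to $0$, by the Riemann--Lebesgue lemma and dominated convergence. The monomials with $(S_0,S_1,S_2)=0$ add up to the nonlinearity of $v$ with coefficients $g*a(\cdot,0)$. Their contributions and $S(t)v(0)$ add up to $v$.
\end{proof}

\section{The amplifier}\label{sec-amp}

\subsection{Statement of the result}
Let $P$ be a large integer, and put
\[
M=P^{120},\qquad h=M^{-3}.
\]
On the time interval $[0,P+1]$ we consider the following rescaled form of \eqref{rs}:
\begin{equation}\label{amp}
i(\partial_t+\zeta\partial_y)a_\zeta=\mu P^{-2}\CR_k(a)_\zeta+\mu\sum_{l<k}\gamma_l(t)\CR_l(a)_\zeta ,
\end{equation}
where the $\gamma_l$ are real and bounded. The total size and the early size of $\gamma$ are
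\[
|\gamma|=\sum_{l<k}\|\gamma_l\|_{L^1(0,P+1)},\qquad |\gamma|_\ear=\sum_{l<k}\|\gamma_l\|_{L^1(0,t_*)},
\]
with $t_*$ as in the next statement. We write $\delta_\zeta$ for the unit vectors of $\ell^1(\rr)$.

\begin{proposition}\label{prop-amp}
There are integers $\xi_0<0$, $t_*\ge2$ and $F\ge t_*+3$, depending only on $k$, such that the following holds for all large $P$. Put $\omega_m=\xi_0(1+hm)$.

For every $\alpha\in\rr$ there is a solution $A^\alpha$ of \eqref{amp} with $\gamma=0$ which has finitely many nonzero components, all smooth and compactly supported in $\{y>0\}$. There are also real-linear maps $\gamma\mapsto B_m[\gamma]\in C([0,P+1])$, indexed by the integers $|m|\le CM$ and independent of $\alpha$, with these properties.
\begin{itemize}
\item[(a)] If $|\gamma|\le P^{-C}$, the solution $a$ of \eqref{amp} with datum $A^\alpha(0)$ exists on $[0,P+1]$. It satisfies $\|a(t,y)\|_{\ell^1}\le C$ and
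\[
\Big\|a(t,0)-\sum_me^{i\alpha m^3}B_m[\gamma](t)\,\delta_{\omega_m}\Big\|_{\ell^1}\le P^C|\gamma|^2 .
\]
\item[(b)] $|B_m[\gamma]|\le C|\gamma|_\ear$, and $B_m[\gamma](t)=0$ for $|t-F|>Ch$.
\item[(c)] If all $\gamma_l\ge0$ and $\int_0^2\gamma_{k-1}\,dt\ge\frac12|\gamma|_\ear$, then
\[
\int\sum_m|B_m[\gamma]|^2\,dt\ge c\,hMP^{-10}|\gamma|_\ear^2 .
\]
\end{itemize}
\end{proposition}

The solution $A^\alpha$ has two parts. The {\it emitter} leaves behind a wave of frequency $0$ when $\gamma\neq0$. The {\it lens} converts part of this wave into waves of frequencies $\omega_m$, which meet at $y=0$ at time $F$.

\subsection{Ingredients of the proof}
The frequencies come from symmetric solutions of the Prouhet--Tarry--Escott problem; see \cite{BI} for these. We need solutions that have no further resonances. Below, $e_j$ denotes a coordinate vector.

\begin{lemma}\label{lem-freq}
Let $r\in\{4,5\}$. There are integers $\xi_0<\dots<\xi_{2r-1}$ and a vector of signs $\epsilon=(\epsilon_j)$, with $\epsilon_0=-1$, such that:
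\begin{itemize}
\item[(a)] $\sum_j\epsilon_j\xi_j^d=0$ for $0\le d\le 2r-6$;
\item[(b)] if $\mathbf n\in\zz^{2r}$ satisfies $\sum|\mathbf n_j|\le2k+1$, $\sum \mathbf n_j=1$ and $(\sum \mathbf n_j\xi_j)^2=\sum \mathbf n_j\xi_j^2$, then $\mathbf n\in e_{j}+\zz\epsilon$ for some $j$;
\item[(c)] $\epsilon_1=1$ if $r=5$.
\end{itemize}
These properties are preserved by translations and positive dilations of $(\xi_j)$.
\end{lemma}

\begin{proof}
Let $H$ be the hyperplane $\sum x_j=0$ in $\mathbb P^{r-1}$. Put $\mathcal V=H$ if $r=4$, and $\mathcal V=H\cap\{\sum x_j^3=0\}$ if $r=5$. The latter is the Clebsch cubic surface, which is smooth and has a rational point. A smooth cubic surface over $\mathbb Q$ with a rational point is unirational over $\mathbb Q$; this theorem of B. Segre is contained in \cite[Theorem 1]{Ko}. So in both cases $\mathcal V$ is irreducible, lies in no quadric of $H$, and has a Zariski dense set of rational points.

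We take the numbers $\pm x_j$, with signs $\pm$, for an integer point of $\mathcal V$. Then (a) holds. Let $\mathbf n_j^\pm$ be the coefficient of $\pm x_j$, and put $s_j=\mathbf n_j^++\mathbf n_j^-$ and $d_j=\mathbf n_j^+-\mathbf n_j^-$. The equation in (b) reads
\[
\Big(\sum d_jx_j\Big)^2=\sum s_jx_j^2 .
\]
There are finitely many such equations. We choose the point so that the $\pm x_j$ are distinct, and so that it satisfies only those equations which hold on all of $H$.

For such an equation, $\sum s_jx_j^2$ has rank at most one on $H$. If no $s_j$ vanished, this rank would be at least $r-2\ge2$. So some $s_j$ vanishes, and the other variables are coordinates on $H$. As $\sum s_j=1$, it follows that $s=e_{j_0}$ for some $j_0$. Then $d=\pm e_{j_0}+\tau(1,\dots,1)$, and $\tau$ is even because $d\equiv s$ modulo $2$. This is (b).

For $r=5$, Newton's identities show that the two monic quintics whose roots are the two sign classes have the same derivative. By Rolle's theorem, exactly one root of each lies below the smallest zero of this derivative. So the two smallest numbers have opposite signs. Reversing all signs if necessary, we get $\epsilon_0=-1$ and (c). The last assertion is immediate.
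\end{proof}

The second ingredient is Behrend's construction \cite{Be}.

\begin{lemma}\label{lem-behrend}
Fix a positive integer $K$ and $\delta>0$. For large $Q$ there is a set $\CS\subset\{0,\dots,Q\}$ with $|\CS|\ge Q^{1-\delta}$ in which the equations
\[
\kappa q+\kappa'q'=(\kappa+\kappa')q'',\qquad \kappa,\kappa'\in\{1,\dots,K\},
\]
have only the solutions $q=q'=q''$.
\end{lemma}

\begin{proof}
Fix an integer $d>2/\delta$ and let $b=\lfloor Q^{1/d}/(2K)\rfloor$. Consider the integers with $d$ digits in base $2Kb$, all digits being less than $b$. At least $b^{d-2}/d$ of them have their digit vectors on one sphere centered at $0$. The equations involve no carries, so they hold for the digit vectors. Since the ball is strictly convex, these vectors coincide.
\end{proof}

The third one is an averaged form of Weyl's differencing argument.

\begin{lemma}\label{lem-weyl}
Let $|\mathsf c_m|\le1$ for the integers $|m|\le L$, where $L\geq1$, and let $R>48L^3$ be an integer. Then
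\[
\sum_{\alpha\in\frac{2\pi}R\{1,\dots,R\}}\ \sup_{\theta,\theta'}\Big|\sum_{|m|\le L}\mathsf c_me^{i(\alpha m^3+\theta'm^2+\theta m)}\Big|\le CRL^{7/8}.
\]
\end{lemma}

\begin{proof}
Put $\Delta_df(m)=f(m+d)\overline{f(m)}$, and extend $\mathsf c$ by zero. Squaring three times and using the Cauchy--Schwarz inequality, we bound the eighth power of the modulus of the inner sum by
\[
CL^4\sum_{|d_1|,|d_2|,|d_3|\le2L}e^{6i\alpha d_1d_2d_3}\sum_m\Delta_{d_1}\Delta_{d_2}\Delta_{d_3}\mathsf c\,(m).
\]
This does not depend on $\theta,\theta'$. Averaging in $\alpha$ removes all terms with $d_1d_2d_3\ne0$, so the average is at most $CL^7$. Now apply H\"older's inequality.
\end{proof}

\subsection{The unperturbed solution}
We apply Lemma \ref{lem-freq} twice. With $r=5$ we obtain integers
\[
\xi_0<\xi_1=0<\xi_2<\dots<\xi_9
\]
and signs $\epsilon_j$. With $r=4$ we obtain integers $0=\lambda_0<\lambda_1<\dots<\lambda_7$, and we arrange that $\lambda_1\ge2\xi_9$. Fix a smooth $\chi:\rr\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put
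\begin{gather*}
D=\xi_3-\xi_2,\qquad W=4(\lambda_7+|\xi_0|),\qquad t_*=2W+1,\\
W'=W+\lambda_7t_*,\qquad \Lambda=t_*+W'+2 .
\end{gather*}
Choose $C_0\ge1$ such that
\begin{equation}\label{C0}
\max_{0\le j\le9}|p-\xi_jr|\le C_0\max_{j=2,3}|p-\xi_jr|\qquad\text{for all }p,r\in\rr .
\end{equation}
Then choose an integer $F\ge(\xi_9+1)(\Lambda+2)+10C_0$, and put
\[
L_0(t)=\xi_0(t-F),\qquad Y=L_0(\Lambda).
\]
All these numbers depend only on $k$. From now on $P$ is large.

\subsubsection{The emitter}
Consider the free pulses
\[
A^{\rm fr}_{\lambda_j}(t,y)=\chi\Big(\frac{y-Y-\lambda_jt}W\Big),\qquad 1\le j\le7,
\]
all other components being zero. Their supports are disjoint for $t\ge t_*$, and
\begin{equation}\label{plateau}
A^{\rm fr}_{\lambda_1}=\dots=A^{\rm fr}_{\lambda_7}=1\quad\text{for }0\le t\le2,\ |y-Y|\le2|\xi_0| .
\end{equation}
The emitter is the solution of \eqref{amp} with $\gamma=0$ which equals $A^{\rm fr}$ at time $t_*$.

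By Lemma \ref{lem-freq} (b), it has only the frequencies $\lambda_0,\dots,\lambda_7$. On $[0,t_*]$ it equals $A^{\rm fr}+O(P^{-2})$ in $\CX$, and it is supported in $|y-Y|\le W'$. For $t\ge t_*$ it consists of the seven separate pulses, multiplied by phases; its zero mode vanishes. In particular, it is supported in
\[
\CE=\{(t,y):y\ge Y-W'+\lambda_1(t-t_*)_+\}.
\]

\subsubsection{The geometry of the lens}
Put $d_j=\xi_j-\xi_0$. For $4\le j\le9$ choose positive integers $\kappa_j,\kappa_j'$ with
\begin{equation}\label{kappa}
\frac{\kappa_j}{d_2}+\frac{\kappa_j'}{d_j}=\frac{\kappa_j+\kappa_j'}{d_3}.
\end{equation}
Let $Q=M^2/P^2$. Lemma \ref{lem-behrend} provides a set $\CS\subset\{0,\dots,Q\}$ for these coefficients, with $|\CS|\ge Q/P$. For $q\in\CS$ and $2\le j\le9$ put
\begin{gather*}
t_q=\Lambda+q/Q,\qquad y_q=L_0(t_q),\\
L_{q,j}(t)=y_q+\xi_j(t-t_q)=L_0(t)+d_j(t-t_q).
\end{gather*}
By the choice of $F$,
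\begin{equation}\label{Llarge}
L_{q,j}(t)\ge10C_0\ \text{ for }t\ge0,\qquad L_0(t)\ge10C_0\ \text{ for }t\le\Lambda+2 .
\end{equation}
In $[0,P+1]\times\rr$ we define the {\it lens tubes} and the {\it signal tubes}
\begin{align*}
\ST_{q,j,n}&=\{|y-(1+hn)L_{q,j}(t)|\le h\},&&n\in D\zz,\ |n|\le M,\\
\ST_m&=\{|y-(1+hm)L_0(t)|\le3C_0h\},&&m\in\zz,\ |m|\le C_0M .
\end{align*}
Their velocities are $\xi_{j,n}:=\xi_j(1+hn)$ and $\omega_m$. These numbers are distinct from each other and from the $\lambda_j$. Finally, put
\[
\phi_{j,n}(t,y)=\sum_{q\in\CS}\chi\Big(\frac{y-(1+hn)L_{q,j}(t)}h\Big).
\]
A {\it crossing point} is a point that lies in some tube $\ST_{q_j,j,n_j}$ for every $j=2,\dots,9$.

\begin{lemma}\label{lem-geom}
The tubes have the following properties.
\begin{itemize}
\item[(a)] The lens tubes lie in $\{y>0\}\setminus\CE$, and those with the same $j$ are pairwise disjoint. The signal tubes are pairwise disjoint in $\{t\le\Lambda+2\}$.
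\item[(b)] A crossing point satisfies $\Lambda-1\le t\le\Lambda+2$ and $|y-Y|\le2|\xi_0|$. It lies in a tube $\ST_m$, and
\begin{equation}\label{exact}
\sum_{j=2}^9\epsilon_j\xi_{j,n_j}=\omega_m,\qquad
\sum_{j=2}^9\epsilon_j\xi_{j,n_j}^2=\omega_m^2,\qquad
\sum_{j=2}^9\epsilon_j\xi_jn_j^3=\xi_0m^3 .
\end{equation}
\item[(c)] Let $m\in D\zz$, $|m|\le cM$ and $|t'-F|\le ch$. The line of velocity $\omega_m$ through $(t',0)$ spends a time at least $cP^{-3}$ at crossing points of $\ST_m$ where all eight functions $\phi_{j,n_j}$ equal $1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On $\ST_{q,j,n}$ we have
\begin{equation}\label{bundle}
|y-L_{q,j}(t)|\le ChMP=\frac C{PQ}.
\end{equation}
Since $|L_{q,j}-L_{q',j}|\ge1/Q$ for $q\neq q'$, tubes with the same $j$ and different $q$ are disjoint. The other disjointness statements, and the inequality $y>0$, follow from \eqref{Llarge}. Moreover,
\[
L_{q,j}(t)\le Y+\xi_j(t-\Lambda)\le Y-W'-2+\lambda_1(t-t_*)_+ ,
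\]
so the lens tubes avoid $\CE$. Taking $t=0$ also shows that $Y>W'$.\smallskip

(b) By \eqref{bundle}, $t_{q_j}=t-(y-L_0(t))/d_j+O(1/(PQ))$. Then \eqref{kappa} shows that the integer $\kappa_jq_2+\kappa_j'q_j-(\kappa_j+\kappa_j')q_3$ is $O(1/P)$, hence zero. By the choice of $\CS$, all $q_j$ have the same value $q$. Comparing \eqref{bundle} for $j=2,3$ gives $|t-t_q|+|y-y_q|\le ChMP$, which implies the first assertion.

Introduce coordinates $(p,r)$ by $y=y_q(1+hp)$ and $t=t_q+hy_qr$. Then $|r|\le CMP$ and, with $L_{q,0}=L_0$,
\begin{equation}\label{coords}
y-(1+hn)L_{q,j}(t)=hy_q\,(p-\xi_jr-n-hn\xi_jr).
\end{equation}
For $|n|\le C_0M$ the last term in the bracket is $O(P/M)$. Thus $|p-\xi_jr-n_j|\le2/y_q$ for $2\le j\le9$.

As $n_2,n_3\in D\zz$, there are integers $p_*,r_*$ with $n_j=p_*-\xi_jr_*$ for $j=2,3$. By \eqref{C0},
\[
|(p-p_*)-\xi_j(r-r_*)|\le2C_0/y_q\qquad(0\le j\le9).
\]
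Since $y_q\ge10C_0$ and the $n_j$ are integers, $n_j=p_*-\xi_jr_*$ for all $2\le j\le9$. Put $m=p_*-\xi_0r_*$. Then $|m|\le C_0M$ by \eqref{C0}, and the point lies in $\ST_m$ by \eqref{coords}.

To obtain \eqref{exact}, apply Lemma \ref{lem-freq} (a) to the polynomials
\[
\xi\big(1+h(p_*-\xi r_*)\big),\qquad \xi^2\big(1+h(p_*-\xi r_*)\big)^2,\qquad \xi(p_*-\xi r_*)^3 .
\]
They have degree at most four in $\xi$, and they vanish at $\xi_1=0$.\smallskip

(c) Let $q\in\CS$ and $r\in D\zz$ with $|r|\le cM$. Put $p=m+\xi_0r$ and $n_j=p-\xi_jr$. Then $n_j\in D\zz$, and $|n_j|\le M$ if $c$ is small. By \eqref{coords}, the point with coordinates $(p,r)$ lies within $O(h/M)$ of the axes of $\ST_m$ and of the eight tubes $\ST_{q,j,n_j}$. So all $\phi_{j,n_j}$ equal $1$ on a disc around it of radius comparable to $h$. If $c$ is small, the given line spends a time at least $ch$ in this disc. The discs are disjoint for different $(q,r)$. The total time is therefore at least $c|\CS|Mh\ge cP^{-3}$.
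\end{proof}

\subsubsection{The resonances of the lens}
At a given point, call a frequency $\xi_{j,n}$ {\it present} if the point lies in some $\ST_{q,j,n}$. By Lemma \ref{lem-geom} (a), at most one frequency is present for each $j$. We write $z^{[1]}=z$ and $z^{[-1]}=\bar z$, and we denote the real differential of $\CR_k$ by $\CR_k'$.

\begin{lemma}\label{lem-lens}
Fix a point, and let $\mathsf c\in\ell^1(\rr)$ be supported on the frequencies present there.
\begin{itemize}
\item[(a)] For $l\le k$, $\CR_l(\mathsf c)_\zeta$ equals $\mathsf c_\zeta$ times a real polynomial in the $|\mathsf c_\eta|^2$.
\item[(b)] If the point is not a crossing point, then $\CR_k'(\mathsf c)b=Vb$ for every $b$ supported on $\{0\}\cup\{\omega_m:|m|\le C_0M\}$. Here $V$ is a real polynomial in the $|\mathsf c_\eta|^2$.
\item[(c)] At a crossing point in $\ST_m$, for $z,z'\in\cc$,
\[
\CR_k'(\mathsf c)(z\delta_0+z'\delta_{\omega_m})=(Vz+\bar Kz')\delta_0+(Vz'+Kz)\delta_{\omega_m}.
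\]
Here $V$ is as in (b), $K=\Pi\prod_{j=2}^9\mathsf c_{\xi_{j,n_j}}^{[\epsilon_j]}$, and $\Pi$ is a nonzero polynomial in the $|\mathsf c_\eta|^2$ with positive integer coefficients.
\end{itemize}
\end{lemma}

\begin{proof}
Take a resonant monomial in the present frequencies and in at most one further factor, of frequency $0$ or $\omega_m$. Each of its frequencies lies within $O(hM)$ of one of the $\xi_j$. Let $\mathbf n_j$ be the number of unconjugated factors near $\xi_j$ minus the number of conjugated ones. The integer $(\sum\mathbf n_j\xi_j)^2-\sum\mathbf n_j\xi_j^2$ is $O(hM)$, hence zero. By Lemma \ref{lem-freq}, $\mathbf n=e_j+\tau\epsilon$ with $\tau\in\zz$, and $\epsilon_0=-1$, $\epsilon_1=1$.

If there is no further factor, then $\mathbf n_0=\mathbf n_1=0$. This forces $j\ge2$ and $\tau=0$, and proves (a).

Otherwise $|\mathbf n_0|+|\mathbf n_1|=1$. As $\mathbf n_0+\mathbf n_1\ge0$, the further factor is unconjugated, and $(j,\tau)$ is one of $(0,0)$, $(1,0)$, $(0,1)$, $(1,-1)$. The first two cases give the term $Vb$. The last two involve all eight families, so they occur only at crossing points. There, by \eqref{exact}, they are indeed resonant, and they send the frequency $0$ to $\omega_m$ and $\omega_m$ to $0$. The other $2k-8\geq0$ factors form conjugate pairs, which gives $\Pi$.
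\end{proof}

By Lemma \ref{lem-lens} (a), the system \eqref{amp} with $\gamma=0$ has a solution with components
\[
A_{\xi_{j,n}}=\phi_{j,n}\exp\big(i\alpha\xi_jn^3/\xi_0+i\vartheta_{j,n}\big),\qquad \vartheta_{j,n}(0,\cdot)=0 .
\]
The real phases $\vartheta_{j,n}$ are obtained by integration along characteristics. They do not depend on $\alpha$, and $|\vartheta_{j,n}|\le CP^{-2}t$. This solution is the lens.

We define $A=A^\alpha$ as the sum of the emitter and the lens. Their supports are disjoint, so $A$ is a solution. It has at most $CM$ nonzero components, it is supported in $\{y>0\}$, and $\|A(t,y)\|_{\ell^1}\le C$.

\subsection{The perturbed solution}

\begin{proof}[Proof of Proposition \ref{prop-amp}]
{\it Step 1: linearization.} Consider
\begin{equation}\label{lin}
i(\partial_t+\zeta\partial_y)b_\zeta=\mu P^{-2}\big(\CR_k'(A)b\big)_\zeta+f_\zeta,\qquad b(0)=0 .
\end{equation}
We claim that
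\begin{equation}\label{lin-est}
\sup_t\|b(t)\|_\CX\le CM^{2k}\int_0^{P+1}\|f\|_\CX\,dt .
\end{equation}
At each point we have $\|\CR_k'(A)b\|_{\ell^\infty}\le C\|b\|_{\ell^\infty}$. Hence $\sup_{t,y,\zeta}|b_\zeta|\le C\int\|f\|_\CX$, by Gronwall's lemma. Next, $b_\eta$ or $\overline{b_\eta}$ can occur in $(\CR_k'(A)b)_\zeta$ only if, respectively,
\[
(\zeta-\eta,\zeta^2-\eta^2)=(S_1,S_2)\qquad\text{or}\qquad(\zeta+\eta,\zeta^2+\eta^2)=(S_1,S_2),
\]
where $(S_1,S_2)$ is determined by $2k$ frequencies of $A$. Each of these systems has at most two solutions with $\zeta\ne\eta$. So, with at most $CM^{2k}$ exceptional values of $\zeta$, we have $|(\CR_k'(A)b)_\zeta|\le C|b_\zeta|$ and therefore $\sup|b_\zeta|\le C\int\sup_y|f_\zeta|$. Summing over $\zeta$ proves \eqref{lin-est}.

From now on $b$ is the solution of \eqref{lin} with $f=\mu\sum_{l<k}\gamma_l\CR_l(A)$. As $\|A\|_\CX\le CM$, we have $\|b\|_\CX\le P^C|\gamma|$. On an interval $[0,t]$ where $\varrho=\sup\|a-A\|_\CX\le1$, the estimate \eqref{lin-est} gives
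\[
\|a-A-b\|_\CX\le P^C(\varrho^2+|\gamma|\varrho).
\]
Let $|\gamma|\le P^{-C}$ with $C$ large. A continuity argument shows that $a$ exists on $[0,P+1]$, with
\begin{equation}\label{nonlin-est}
\|a-A\|_\CX\le P^C|\gamma|,\qquad\|a-A-b\|_\CX\le P^C|\gamma|^2 ,
\end{equation}
and with $\|a-A\|_\CX\le1$.\smallskip

\noindent{\it Step 2: the support of $b$.} We claim that the only nonzero components of $b$ are the following:
\begin{itemize}
\item[-] $b_{\lambda_j}$, $1\le j\le7$, supported in $\CE$;
\item[-] $b_0$, supported in $\{y\ge Y-W'\}$;
\item[-] $b_{\xi_{j,n}}$, supported in $\bigcup_q\ST_{q,j,n}$;
\item[-] $b_{\omega_m}$, supported in $\ST_m\cap\{t\ge t_*\}$.
\end{itemize}
Each set is forward invariant under the corresponding characteristics, and $f$ has this form. By Picard iteration, it suffices to check that $\CR_k'(A)$ preserves the form. In $\CE\cap\{t<t_*\}$ only the frequencies $\lambda_0,\dots,\lambda_7$ occur, and Lemma \ref{lem-freq} (b) applies. In $\CE\cap\{t\ge t_*\}$, at most one component of $A$ is nonzero at each point, so $\CR_k'(A)$ does not couple different frequencies. Outside $\CE$ we use Lemma \ref{lem-lens}, and the fact that a crossing point has $t>t_*$ and lies in exactly one signal tube.\smallskip

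\noindent{\it Step 3: emission.} On $[0,t_*]$ the components $b_{\lambda_0},\dots,b_{\lambda_7}$ solve a closed system with bounded coefficients, which does not involve $\alpha$. They are $O(|\gamma|_\ear)$, and
\begin{equation}\label{emit}
i\mu\,b_0(t_*,y)=\sum_{l<k}\int_0^{t_*}\gamma_l(t)\,\CR_l(A^{\rm fr})_0(t,y)\,dt+O(P^{-2}|\gamma|_\ear).
\end{equation}
All functions $\CR_l(A^{\rm fr})_0$ are nonnegative. The frequencies $\lambda_1,\dots,\lambda_7$ are resonant with output $\lambda_0=0$, and $2k-1\ge7$. Hence $\CR_{k-1}(A^{\rm fr})_0\ge1$ on the rectangle in \eqref{plateau}. Under the assumptions of (c), the sum in \eqref{emit} is therefore real and at least $\frac12|\gamma|_\ear$ for $|y-Y|\le2|\xi_0|$.\smallskip

\noindent{\it Step 4: conversion.} For $t\ge t_*$ put $\tilde b_m=e^{-i\alpha m^3}b_{\omega_m}$. By Lemma \ref{lem-lens} and the last identity in \eqref{exact},
\begin{equation}\label{convert}
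\begin{cases}
i\partial_tb_0=\mu P^{-2}\big(Vb_0+\sum_m\overline{K_m}\,\tilde b_m\big),\\
i(\partial_t+\omega_m\partial_y)\tilde b_m=\mu P^{-2}\big(V\tilde b_m+K_mb_0\big),\qquad \tilde b_m(t_*)=0 .
\end{cases}
\end{equation}
The coefficients do not depend on $\alpha$, the function $V$ is real, and $|V|+\sum_m|K_m|\le C$. Each $K_m$ is supported on the crossing points in $\ST_m$ and has argument $O(P^{-2})$. Also, $|K_m|\ge1$ where all eight functions $\phi_{j,n_j}$ equal $1$.

We define $B_m[\gamma](t)=\tilde b_m(t,0)$ for $t\geq t_*$, and $B_m[\gamma](t)=0$ for $t<t_*$. At $y=0$, both $A$ and all other components of $b$ vanish. So (a) follows from \eqref{nonlin-est}. Gronwall's lemma in the supremum norm, applied to \eqref{convert}, gives $|b_0|+|\tilde b_m|\le C|\gamma|_\ear$. Since $\ST_m$ meets $\{y=0\}$ only for $|t-F|\le Ch$, we obtain (b).

Finally, suppose that $\gamma$ is as in (c). For $t_*\le t\le F+1$ we have $b_0(t)=b_0(t_*)+O(P^{-2}|\gamma|_\ear)$. By Step 3 and Lemma \ref{lem-geom} (b), at every crossing point $i\mu b_0$ has argument $O(P^{-2})$ and modulus at least $\frac14|\gamma|_\ear$. Integrate the second equation of \eqref{convert} along the characteristic through $(t',0)$. The integrating factor has modulus one and argument $O(P^{-2})$, so there is no cancellation. By Lemma \ref{lem-geom} (c),
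\[
|B_m[\gamma](t')|\ge cP^{-2}P^{-3}|\gamma|_\ear\qquad\text{for }m\in D\zz,\ |m|\le cM,\ |t'-F|\le ch .
\]
This proves (c).
\end{proof}

\section{Non-uniqueness}\label{sec-chain}

\subsection{Statement of the chain property}
With $F$ as in Proposition \ref{prop-amp}, put
\[
P_n=(F+1)^n,\qquad\rho_n=(F+1)^{-n(n+1)/2}.
\]
Then $\rho_{n-1}=P_n\rho_n$, and $\rho_n$ decays faster than every power of $1/P_n$.

For $P=P_n$, let $M$, $h$ and $A^\alpha$ be as in Section \ref{sec-amp}, and put $\beta=P^{-1/(2k)}$ and $R=M^4$. A {\it layer of level $n$} is a datum for \eqref{rs} of the form
\[
y\mapsto\beta A^\alpha(s,Py),\qquad s\in h\zz\cap[0,1),\quad\alpha\in\tfrac{2\pi}R\{1,\dots,R\}.
\]
A {\it batch} is the list of these $R/h$ layers, in a fixed order. The solution of \eqref{rs} with such a datum is $\beta a(Pt+s,Py)$, where $a$ solves \eqref{amp} with datum $A^\alpha(0)$ and
\begin{equation}\label{gamma}
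\gamma_l(t)=\frac{\beta^{2l}}P\,g_l\Big(\frac{t-s}P\Big)\mathbf 1_{[s,P+s]}(t).
\end{equation}
If $g=\mathbf g$, this solution vanishes at $y=0$. So for any sequence of layers the relation (a) below has the trivial solution $g^j=\mathbf g$. The point is that it may have a second one.

\begin{proposition}\label{prop-chain}
For every large $n_0$ there are a sequence of layers, of levels $n_0=n(1)\le n(2)\le\cdots\to\infty$, and coefficient vectors $g^0,g^1,\dots$ with the following properties. The solution $a^j$ of \eqref{rs} with coefficients $g^j$, whose datum is the $j$-th layer, exists on $[0,1]$. Moreover, for $j\ge1$:
\begin{itemize}
\item[(a)] $g^{j-1}=g^j*a^j(\cdot,0)$;
\item[(b)] $0\le g_l^{j-1}\le CP_{n(j)}^{-2}$ for $l<k$;
\item[(c)] $\|a^j(t,y)\|_{\ell^1}\le CP_{n(j)}^{-1/(2k)}$, and $\sum_{j:\,n(j)=n}\|a^j(t,0)\|_*\le CP_n^{-2}$ for all $n$ and $t$;
\item[(d)] $\int_0^tg^{j-1}_{k-1}>0$ for every $t>0$.
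\end{itemize}
\end{proposition}

\subsection{From one level to the next}
A {\it field} is a uniformly bounded family $Z(t)$, $0\le t\le1$, of rotation invariant random variables whose moments are measurable in $t$. We put
\[
E(Z)=\int_0^1\EE|Z(t)|^2\,dt,\qquad g[Z]_{k-j}=\binom{k+1}j\binom kj\,\EE|Z|^{2j}.
\]
To {\it add a layer} to $Z$ means to solve \eqref{rs} on $[0,1]$ with that datum and coefficients $g[Z]$, and then to add to $Z(t)$ an independent copy of $Z[a(t,0)]$, where $a$ is the solution. By \eqref{moments}, this replaces $g[Z]$ with $g[Z]*a(\cdot,0)$. By \eqref{Zc}, it increases $\EE|Z(t)|^2$ by $\|a(t,0)\|_{\ell^2}^2$, and $|Z(t)|$ by at most $\|a(t,0)\|_*$.

We say that $Z$ is {\it $n$-admissible} if
\[
|Z|\le\frac1{P_n},\qquad\rho_n\le E(Z)\le2\rho_n,\qquad\int_{1/P_n}^1\EE|Z|^2\,dt\le\frac{\rho_n}{10}.
\]

\begin{lemma}\label{lem-level}
Let $n$ be large and let $Z$ be $n$-admissible. By adding a positive number of batches of level $n$, with at most $\rho_n^{-5/4}$ layers in total, one obtains an $(n-1)$-admissible field. Every field $Z'$ that occurs in the process satisfies
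\begin{equation}\label{inter}
|Z'|\le1/P_{n-1},\qquad E(Z')\le2\rho_{n-1}.
\end{equation}
For every $t$, the sum of $\|a(t,0)\|_*$ over the added layers is at most $CP_n^{-2}$.
\end{lemma}

\begin{proof}
Write $P=P_n$ and $\rho=\rho_n$. We add layers one at a time, batch after batch, and stop at the end of the first batch after which $E\ge P\rho$. Let $Z_0=Z,Z_1,\dots$ be the successive fields. We argue by induction. Assume that the process has not stopped at $Z_{J-1}$, that $J-1\le\rho^{-5/4}$, and that \eqref{inter} holds for $Z_0,\dots,Z_{J-1}$.

For each of the first $J$ layers, \eqref{gamma} and \eqref{inter} give $|\gamma|\le CP\rho$. So Proposition \ref{prop-amp} applies. The trace $a(t,0)$ of the layer has $\ell^1$-norm at most $P^C\rho$. If $t\le t_*/P$ or $t\ge1/P_{n-1}$, its norm is at most $P^C\rho^2$. By independence,
\begin{equation}\label{quiet}
\EE|Z_j(t)-Z(t)|^2\le JP^C\rho^4\le\rho^2\quad\text{for such $t$ and for }j\le J .
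\end{equation}

The variable $Z_j-Z$ is centered and independent of $Z$. Taylor's formula and \eqref{quiet} therefore give $|g[Z_j]-g[Z]|\le C\rho^2$ on $[0,t_*/P]$, for $j<J$. Let $\gamma^s$ be given by \eqref{gamma} with $g=g[Z]$. By linearity and Proposition \ref{prop-amp} (a), (b), the trace of each of the first $J$ layers is
\begin{equation}\label{trace}
a(t,0)=\beta\sum_me^{i\alpha m^3}B_m[\gamma^s](Pt+s)\,\delta_{\omega_m}+O_{\ell^1}(P^C\rho^2).
\end{equation}

By admissibility, $\gamma^s\ge0$ and
\begin{gather*}
\int_0^2\gamma^s_{k-1}\ge\tfrac9{10}\,k(k+1)\beta^{2k-2}E(Z),\\
|\gamma^s|_\ear\le\big(k(k+1)\beta^{2k-2}+CP^{-2}\big)E(Z).
\end{gather*}
As $\beta^{2k-2}\ge1/P$, Proposition \ref{prop-amp} (c) applies. Moreover, $\beta|\gamma^s|_\ear$ is comparable to
\[
\sigma:=\beta^{2k-1}\rho\in[\rho/P,\rho].
\]

We now compare the gain and the cost of a complete batch. The errors in \eqref{trace} are negligible, since $\rho$ decays faster than every power of $1/P$. The batch increases $E$ by at least
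\begin{equation}\label{gain}
c\,\frac Rh\cdot\frac1P\cdot hMP^{-10}\sigma^2=cRMP^{-11}\sigma^2 .
\end{equation}
For fixed $t$, the main term in \eqref{trace} is nonzero for at most $C$ values of $s$. For each of them we sum over $\alpha$ with Lemma \ref{lem-weyl}, recalling that $\omega_m$ is affine in $m$. This gives
\begin{equation}\label{cost}
\sum_{\rm batch}\|a(t,0)\|_*\le CRM^{7/8}\sigma .
\end{equation}

Consider the batches that precede the one containing the $J$-th layer. They leave $E<P\rho$, so by \eqref{gain} their number is at most $CP^{12}\rho/(RM\sigma^2)$. The last batch, complete or not, contributes at most $P^C\rho$ to the sum of the norms and at most $P^C\rho^2$ to $E$. Consequently $J\le P^C/\rho\le\rho^{-5/4}$ and $E(Z_J)\le2P\rho$. By \eqref{cost}, the sum of $\|a(t,0)\|_*$ over the first $J$ layers is at most
\[
CP^{12}\frac\rho\sigma M^{-1/8}+P^C\rho\le CP^{13}P^{-15}=CP^{-2}.
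\]
Thus $|Z_J|\le P^{-1}+CP^{-2}\le1/P_{n-1}$. This closes the induction and shows that the process stops.

The final field has $E\ge\rho_{n-1}$. By \eqref{quiet}, the integral of its second moment over $[1/P_{n-1},1]$ is at most $\rho/10+\rho^2\le\rho_{n-1}/10$. So it is $(n-1)$-admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-chain}]
Let $L>n_0$. If $\theta$ is uniformly distributed on $[0,2\pi]$, the field $(P_L\rho_L)^{1/2}\mathbf 1_{[0,1/P_L]}(t)e^{i\theta}$ is $L$-admissible. Apply Lemma \ref{lem-level} for $n=L,L-1,\dots,n_0$, and number the layers in the reverse of the order in which they were added. Let $g^{j,L}$ be the coefficient vector used to solve for the $j$-th layer, let $a^{j,L}$ be the solution, and let $g^{0,L}$ be the coefficient vector of the final field.

This finite chain satisfies (a), (b), (c). By \eqref{inter} and admissibility, it also satisfies
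\begin{equation}\label{closed}
\|g^{j,L}_l\|_{L^1}\le C\rho_{n(j)-1}\quad(l<k),\qquad
\int_0^{1/P_n}g_{k-1}^{j-1,L}\ge\rho_n\quad(n(j)\le n\le L).
\end{equation}

The number of layers of level $n$ is bounded independently of $L$. By a diagonal argument, along some sequence $L\to\infty$ each of these numbers is eventually constant, and each $g^{j,L}$ converges weak-$*$ in $L^\infty$ to some $g^j$. The bounds (b) and \eqref{closed} pass to the limit. This gives (d). It also shows, by Proposition \ref{prop-amp} (a), that $a^j$ exists on $[0,1]$.

For every $\Phi\in C([0,1];\CX)$, weak-$*$ convergence implies that
\[
\int_0^t(g_l^{j,L}-g_l^j)(s)\,\Phi(s)\,ds\to0\quad\text{in $\CX$, uniformly in }t .
\]
Therefore $a^j$ satisfies Duhamel's formula with coefficients $g^{j,L}$ up to $o(1)$. By stability, $a^{j,L}\to a^j$ in $C([0,1];\CX)$. This gives (c). It also gives (a), because $g*\mathsf c$ is linear in $g$ and continuous in $\mathsf c$.
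\end{proof}

\subsection{The two solutions}

\begin{proof}[Proof of Theorem \ref{th-main1}]
By the scaling $u\mapsto\lambda^{1/k}u(\lambda^2t,\lambda x)$ we may assume $T=1$. Take $n_0$ large and $\delta>0$ small. Denote by $(g^{j,1},a^{j,1})$ the chain of Proposition \ref{prop-chain}. Denote by $(g^{j,0},a^{j,0})$ the chain with the same layers and with $g^{j,0}=\mathbf g$. It also satisfies (a), (b), (c).

Let $u_0^\nu$ solve \eqref{nlsg} with coefficients $g^{0,\nu}$ and datum $v(0)$. Then $u_0^0=v$. By (b) and stability, $u_0^1$ exists on $[0,1]$ and tends to $v$ in $C([0,1];\WA)$ as $n_0\to\infty$. Fix $R_0\ge1/\e$ such that $v(0)\not\equiv0$ on $(-\infty,R_0]$.

We construct inductively radii $R_j\ge R_{j-1}+1$, test functions $\varphi_{j-1}$, and solutions $u_j^\nu\in C([0,1];\WA)$ of \eqref{nlsg} with coefficients $g^{j,\nu}$. They will satisfy $u_j^0(0)=u_j^1(0)$, and this datum will equal $v(0)$ on $(-\infty,R_0]$.

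Suppose that $u_{j-1}^\nu$ and $R_{j-1}$ are given. The functions $u_{j-1}^0$ and $u_{j-1}^1$ cannot agree on $[0,1/j]$. Otherwise, subtracting their equations and using (b) and (d), we would get $u_{j-1}^0(t)=0$ for some $t$. Uniqueness in $\WA$ would then give $u_{j-1}^0(0)=0$, which is false. So there is $\varphi_{j-1}\in C_c^\infty((0,1/j)\times\rr)$ with
\[
\langle u_{j-1}^1-u_{j-1}^0,\varphi_{j-1}\rangle=1 .
\]
By (a), Lemma \ref{lem-avg} applies to $a^{j,\nu}$ and $u_{j-1}^\nu$. We use the same $N$ for $\nu=0,1$, and we call $w_j^\nu$ the function \eqref{wN} and $u_j^\nu$ the resulting solution. Then $w_j^0(0)=w_j^1(0)\in C_c^\infty(\rr)$. By Lemma \ref{lem-avg} and \eqref{wN-bound}, we can take $N$ so large that:
\begin{itemize}
\item[i)] $|u_j^\nu-u_{j-1}^\nu-w_j^\nu|\le2^{-j}\delta$;
\item[ii)] $|w_j^\nu(t,x)|\le\|a^{j,\nu}(t,0)\|_*+2^{-j}\delta$ for $|x|\le R_{j-1}$;
\item[iii)] $w_j^\nu(0,x)=0$ for $x\le R_{j-1}$;
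\item[iv)] $|\langle u_j^\nu-u_{j-1}^\nu,\varphi_{j'}\rangle|\le2^{-j-2}$ for all $j'<j$.
\end{itemize}
As $w_j^\nu\in C([0,1];C_0(\rr))$, we can then choose $R_j$ such that $|w_j^\nu|\le2^{-j}\delta$ for $|x|\ge R_j$. This completes the construction.

For given $x$, the condition $R_{j-1}<|x|<R_j$ holds for at most one $j$. For that $j$ we use \eqref{wN-bound} and the first bound in (c). For the others we use the choice of $R_j$, or ii) and the second bound in (c). We obtain
\[
\sum_{j\ge J}|u_j^\nu-u_{j-1}^\nu|\le CP_{n(J)}^{-1/(2k)}+2^{2-J}\delta\qquad\text{on }[0,1]\times\rr .
\]
Hence $u_j^\nu$ converges uniformly to some $u^\nu\in C([0,1];C_0(\rr))$. Also $\|u^\nu-v\|_{L^\infty}<\e$ if $n_0$ is large and $\delta$ is small. Since $g^{j,\nu}\to\mathbf g$ in $L^\infty$, both limits solve \eqref{nls}.

Their common datum is $v(0)+\sum_jw_j^0(0)$. By iii), this sum is locally finite and vanishes on $(-\infty,R_0]$. Finally, iv) gives $|\langle u^1-u^0,\varphi_j\rangle|\ge\frac12$ for every $j$. So the two solutions differ on every time interval $[0,t]$.
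\end{proof}

\section{Uniqueness under local regularity}\label{sec-uniq}

The construction above sends waves of arbitrarily high frequency, and slowly decaying amplitude, through every bounded interval. We now show that this cannot be avoided. The idea is to control the high frequencies everywhere by their size on $I$, at the price of a logarithmic loss in the remaining ones.

\begin{proof}[Proof of Theorem \ref{th-main2}]
We may assume $I\subset(-1,1)$ and $s<1$. In this proof $C_1$ denotes absolute constants. The constants $C$ may depend on the solutions, but not on the parameters $\lambda$ and $X$ below.

Let $K>0$ be a Lipschitz constant of $f$ on a disc containing the values of both solutions. Fix $0<T'<T$ and a smooth function $\psi(t)$ which equals $1$ on $[0,T']$ and vanishes near $T$. Extend $w=\psi\,(u^1-u^0)$ by zero for $t\notin[0,T]$. Since $w(0)=0$,
\[
i\partial_tw+\tfrac12\partial_x^2w=\Phi\ \text{ on }\rr^2,\qquad|\Phi|\le K|w|+C\mathbf 1_{[T',T]}(t).
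\]
Let $X\ge\lambda\ge2$, and put
\[
\hat w(\omega,x)=\int e^{(i\omega-\lambda)t}w(t,x)\,dt,\qquad
[w]=\operatorname*{ess\,sup}_x\frac{\|\hat w(\cdot,x)\|_{L^2}}{1+|x|/X}.
\]
By Plancherel's theorem, $\|\hat w(\cdot,x)\|_{L^2}\le C$, $\|\hat w\|_{L^2_\omega H^s(I)}\le C$, and
\begin{equation}\label{Phi}
[\Phi]\le K[w]+Ce^{-\lambda T'} .
\end{equation}
For each $\omega$, the function $\hat w(\omega,\cdot)$ is bounded and solves
\[
\hat w''+\zeta^2\hat w=2\hat\Phi,\qquad\zeta^2=2(\omega+i\lambda).
\]
We choose the root $\zeta=\zeta_1+i\zeta_2$ with $\zeta_1,\zeta_2>0$; then $\zeta_1\zeta_2=\lambda$. Fix $x$ with $|x|\le X^2$, and put $\ell=X+|x|$.\smallskip

\noindent{\it Frequencies with $\zeta_2\ge1/\ell$.} We have
\[
\hat w(x)=\frac1{i\zeta}\int e^{i\zeta|x-y|}\hat\Phi(y)\,dy .
\]
As $|\zeta|\ge\max(1,\lambda/\zeta_2)$, the kernel at distance $r$ has modulus at most $\min(1,\frac1{\lambda r})e^{-r/(2\ell)}$. By Minkowski's inequality, these frequencies contribute to $\|\hat w(\cdot,x)\|_{L^2}$ at most
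\[
2[\Phi]\int_0^\infty\min\Big(1,\frac1{\lambda r}\Big)e^{-r/(2\ell)}\,\frac{\ell+r}X\,dr\le C_1\frac{\log X}\lambda\,\frac\ell X\,[\Phi].
\]

\noindent{\it Frequencies with $\zeta_2<1/\ell$.} Now $\zeta_1>\lambda\ell$, and $|e^{\pm i\zeta y}|\le e$ for $|y|\le\ell$. The functions $m_\pm(y)=e^{\mp i\zeta y}(\hat w\pm\hat w'/(i\zeta))$ satisfy
\[
2\hat w=e^{i\zeta y}m_++e^{-i\zeta y}m_-,\qquad|m_\pm'|\le\frac{C_1}{\lambda\ell}|\hat\Phi|\quad\text{on }[-\ell,\ell].
\]
Fix $0\le\phi\in C_c^\infty(I)$ with $\int\phi=1$. Integration by parts gives
\[
\Big|\int\phi\,m_\pm\Big|=\Big|\int e^{\mp i\zeta y}\Big(2\phi\mp\frac{\phi'}{i\zeta}\Big)\hat w\,dy\Big|\le C\zeta_1^{-s}\|\hat w(\omega,\cdot)\|_{H^s(I)},
\]
because the factor multiplying $\hat w$ has $H^{-s}$-norm $O(\zeta_1^{-s})$. Moreover, $|m_\pm(x)|\le|\int\phi\,m_\pm|+\int_{-\ell}^\ell|m_\pm'|$. So these frequencies contribute at most
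\[
CX^{-s}+\frac{C_1}\lambda\,\frac\ell X\,[\Phi].
\]

For $|x|>X^2$, the quotient in the definition of $[w]$ is at most $C/X$. Since $\ell/X=1+|x|/X$, we have proved that
\[
[w]\le C_1\frac{\log X}\lambda[\Phi]+CX^{-s}.
\]
Take $X=e^{\theta\lambda}$, with $\theta=1/(2C_1K)$ and $\lambda$ a large integer. By \eqref{Phi}, $[w]\le Ce^{-\lambda\tau}$, where $\tau=\min(T',\theta s)$. Thus, for $t_0<\tau$ and almost every $x$,
\[
\int_0^{t_0}|w(t,x)|^2\,dt\le C(1+|x|)^2e^{-2\lambda(\tau-t_0)}\to0\qquad\text{as }\lambda\to\infty .
\]
Letting $T'\to T$ and using weak-$*$ continuity, we get $u^0=u^1$ on $[0,\min(T,\theta s)]$. The number $\theta s$ depends only on $K$ and $s$, so finitely many repetitions complete the proof.
\end{proof}

\end{document}
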